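\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PPA}{\mathrm{PPA}}
\newcommand{\zs}{\textsc{ZeroSum}}
\newcommand{\chev}{\textsc{Chevalley}}
\newcommand{\bip}{\textsc{Bipartite}}
\newcommand{\free}{\mathit{free}}
\newcommand{\rest}{\mathit{rest}}
\newcommand{\cpy}{\mathit{copy}}

\begin{document}

\title{Oriented Switches and the Complexity of\\ Zero-Sum Subsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $q$ be a power of a prime $p$. By Olson's theorem, every sequence
of $(q-1)m+1$ vectors in $\Z_q^m$ has a nonempty subsequence with sum
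zero. For $q=2$, Gaussian elimination finds one. This paper shows that
for every other $q$, finding one is complete for the class $\PPA_p$.
Hence, for every odd prime $p$, Papadimitriou's search problem for the
Chevalley--Warning theorem is $\PPA_p$-complete, already for diagonal
forms. Finding the $q$-regular subgraph guaranteed by the theorem of
Alon, Friedland, and Kalai is also $\PPA_p$-complete for $q\ge3$, and
finding the uncovered vertex of the cube guaranteed by the theorem of
Alon and F\"uredi is PPAD-hard. All results come from one construction,
a product of linear and quadratic factors that encodes the signed
degrees of an exponentially large bipartite graph. Its intermediate
states cancel because they carry two opposite signs, as in oriented
complementary pivoting.

\medskip\noindent
\textbf{Keywords:} Chevalley--Warning theorem, Combinatorial
Nullstellensatz, Davenport constant, orientation, PPA, PPAD, regular
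subgraph.

\medskip\noindent
\textbf{AMS subject classification:} 68Q17, 11B30, 11T06
\end{abstract}

\section{Introduction}

A basic question of additive combinatorics is how long a sequence in a
finite abelian group can be if no nonempty subsequence has sum zero. For
the group $\Z_q^m$, where $q$ is a power of a prime~$p$, Olson (1969)
showed that the answer is $(q-1)m$. For $q=p$ this follows from the
theorem of Chevalley (1935) and Warning (1935): polynomials over $\F_p$
whose degrees add up to less than the number of variables cannot have
exactly one common zero. Alon, Friedland, and Kalai (1984) used Olson's
theorem to prove that almost regular graphs have regular subgraphs.
These are standard applications of the polynomial method (see Alon,
1999). Their proofs count solutions modulo $p$ and give no efficient way
of finding one.

Papadimitriou (1994) introduced the class $\PPA_p$ for such counting
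arguments, where $\PPA_2$ is the class PPA. He showed that it contains
the problem $\chev_p$ of finding the second common zero. G\"o\"os,
Kamath, Sotiraki, and Zampetakis (2020) obtained a complete problem for
$\PPA_p$ by relaxing the degree condition and adding a symmetry to the
input. They asked if $\chev_p$ itself is complete, and considered this
unlikely. The zero-sum problem, and the subgraph problem whose
complexity was posed as open by Varga (2014), are much more restricted
than $\chev_p$ because all their constraints are linear.

We prove three results. First, finding a zero-sum subsequence at Olson's
bound is $\PPA_p$-complete for every prime power $q\ge3$. In particular,
$\chev_p$ is $\PPA_p$-complete for every odd prime~$p$. Second, the
subgraph problem is $\PPA_p$-complete for the same values of~$q$. For
example, it is $\PPA_3$-complete to find a cubic subgraph of a
multigraph with $n$ vertices, $2n+1$ edges, and maximum degree five.
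Third, the corresponding problem over the integers is PPAD-hard: given
$N-1$ hyperplanes and a vertex of the cube $\{0,1\}^N$ that lies on none
of them, find another such vertex.

The idea behind the proofs comes from the oriented pivoting systems of
V\'egh and von Stengel (2015). In such a system, every intermediate
state of a pivoting path has two opposite signs, so that only the two
ends of the path contribute to a signed count. Their smallest example is
a directed cycle with four arcs, whose two perfect matchings have
opposite sign. If the bits $\alpha,\beta,A,B$ record, in cyclic order,
which arcs are present, then the signed number of perfect matchings is
the Pfaffian
\begin{equation}\label{pf}
\alpha A-\beta B .
\end{equation}
It is zero if there is no matching, and also if there are two.

We use this cancellation as a \emph{constraint}, by requiring that
(\ref{pf}) is nonzero. The two matchings stand for the situation before
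and after one step of a computation. The state in between contains both
of them and is therefore not a solution. In this way a long sequence of
steps can be described by a system in which only the two ends survive.
Moreover, each step adds exactly as many variables as it adds to the
degree, which is what the theorems above require.

Section~\ref{s-prelim} defines the search problems and the signs of
their solutions. Section~\ref{s-switch} builds switches, registers, and
circuits from (\ref{pf}). They are combined in Section~\ref{s-encode},
which proves the central Theorem~\ref{t-encode}. Section~\ref{s-zero}
applies it to zero sums (Theorem~\ref{t-zero}), diagonal forms
(Corollary~\ref{c-chev}), and hyperplanes (Theorem~\ref{t-cube}).
Earlier work is discussed in Section~\ref{s-related}. Regular subgraphs
are the subject of Section~\ref{s-graphs} (Theorem~\ref{t-graph}), and
Section~\ref{s-concl} lists open questions.

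\section{Zero sums and signed solutions}
\label{s-prelim}

This section states the problems, the two results from the literature
that we use, and the type of system that we construct. Throughout, $p$
is a fixed prime and $q$ is a fixed power of~$p$. We write
$[k]=\{1,\ldots,k\}$. Reductions between search problems are many-one
and run in polynomial time.

The problem $\zs_q$ has as input an $m\times n$ matrix $M$ over $\Z_q$
with $n>(q-1)m$. It asks for a nonzero $y\in\{0,1\}^n$ with
$My\equiv0\pmod q$. The problem $\chev_p$ has as input polynomials over
$\F_p$ in $n$ variables, written as sums of monomials, whose degrees add
up to less than~$n$, together with a common zero. It asks for another
common zero.

In the problem $\bip_q$, a bipartite graph of maximum degree at most $q$
has a copy of $\{0,1\}^\ell$ on each side. It is given by a Boolean
circuit that lists the neighbors of a vertex. A left vertex of degree~1
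is given, and the task is to find another vertex whose degree is not
divisible by~$q$. (An edge that is listed at only one of its ends also
counts as an answer. By deleting such edges, one may assume that there
are none.) The class $\PPA_p$ consists of the total search problems that
reduce to $\bip_p$. We use the following two facts.
\begin{itemize}
\item $\chev_p$ belongs to $\PPA_p$ (Papadimitriou, 1994; see also
G\"o\"os et al., 2020).
\item $\bip_q$ is $\PPA_p$-complete for every power $q$ of~$p$
(Hollender, 2021). In Hollender's notation, this problem defines the
class PPA-$q[\#1]$, which depends only on the set of prime factors
of~$q$.
\end{itemize}

The next proposition is the algorithmic form of a known proof of Olson's
theorem by binomial coefficients (compare Varga, 2014). We include it
for completeness.

\begin{proposition}\label{p-member}
Consider homogeneous linear congruences in $n$ variables, where the
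$i$th congruence has a modulus $q_i$ that divides $q$, and
$n>\sum_i(q_i-1)$. Finding a nonzero solution in $\{0,1\}^n$ is in
$\PPA_p$. In particular, $\zs_q$ is in $\PPA_p$.
\end{proposition}

\begin{proof}
Write the $i$th congruence as $L_i(y)=\sum_j a_{ij}y_j\equiv0$ with
$0\le a_{ij}<q$. By Lucas's theorem, it holds for $y\in\{0,1\}^n$ if and
only if $p$ divides $\binom{L_i(y)}{d}$ for $d=1,p,p^2,\ldots,q_i/p$.
This binomial coefficient is the $d$th elementary symmetric polynomial
of the list in which each $y_j$ is repeated $a_{ij}$ times. It has
polynomially many monomials because $q$ is fixed. Substitute
$y_j=x_j^{p-1}$ with $x_j\in\F_p$. The resulting polynomials vanish at
$x=0$, and those for the $i$th congruence have total degree at most
$(p-1)(1+p+\cdots+q_i/p)=q_i-1$. This is an instance of $\chev_p$, and a
common zero $x\ne0$ gives a solution $y\ne0$.
\end{proof}

From now on, all variables take values in $\{0,1\}$ unless stated
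otherwise. A \emph{form} is an affine function of the variables with
integer coefficients. A \emph{literal} is a variable $x_j$ or its
complement $1-x_j$.

\begin{definition}\label{d-system}
A \emph{factor} is an expression of one of three types:
\begin{itemize}
\item a \emph{linear} factor, which is a form $L$, of degree~1;
\item a \emph{binomial} factor $\binom L2=L(L-1)/2$ for a form $L$, of
degree~2;
\item a \emph{Pfaffian} factor $\alpha A-\beta B$ for literals
$\alpha,A,\beta,B$, of degree~2.
\end{itemize}
A \emph{product system} is a list of factors $f_1,\ldots,f_k$ in $N$
variables whose degrees add up to $N-1$. A \emph{solution} is a point
$x\in\{0,1\}^N$ where every factor is a nonzero integer. The
\emph{weight} of $x$ is
\begin{equation}\label{weight}
W(x)=(-1)^{x_1+\cdots+x_N}f_1(x)\cdots f_k(x),
\end{equation}
and the \emph{sign} of a solution is the sign of its weight.
\end{definition}

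Every monomial of $f_1\cdots f_k$ omits some variable, and its
contributions to (\ref{weight}) for the two values of that variable
cancel. Hence the weights add up to zero. So if a product system has a
solution, then it has another one of opposite sign.

As an example, take the variables $z_0,\ldots,z_k$ and the linear
factors $(1-z_{j-1})-z_j$ for $j\in[k]$. These are the expressions
(\ref{pf}) with $\alpha=1-z_{j-1}$, $\beta=z_j$, and $A=B=1$. For
$(z_{j-1},z_j)=(1,0)$ both terms of the $j$th factor are zero. The
remaining points form the path
\[
11\cdots1,\quad 01\cdots1,\quad\ldots,\quad 0\cdots01,\quad 0\cdots00 .
\]
At each inner point of this path, one factor has two terms of opposite
sign and vanishes. The only solutions are the two ends, with weights
$-1$ and~$1$.

\section{Oriented switches}
\label{s-switch}

In this section we extend the preceding example so that it can process
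data. Every part is introduced together with its own variables, and
their number equals the total degree of its factors.

A \emph{chain} $Z$ is a sequence of variables $z_0,\ldots,z_k$ with
$k\ge0$. Each of its $k$ consecutive pairs is used by exactly one
switch, as defined next. The length of a chain is therefore determined
by the number of switches that we place on it. Their order is arbitrary
unless we specify it.

\begin{definition}\label{d-switch}
A \emph{switch} on the chain $Z$ has two \emph{inputs} $y_0$ and $y_1$,
which are forms. It uses a consecutive pair $(a,b)=(z_{j-1},z_j)$ of $Z$
and three new variables $o,A,B$, and has the three factors
\begin{equation}\label{switch}
(1-a)A-bB,\qquad A+o+y_0-2,\qquad B+o+y_1-2 .
\end{equation}
The variable $o$ is its \emph{output} and is denoted by $[Z:y_0,y_1]$.
The switch \emph{jumps} if $(a,b)=(0,1)$.
\end{definition}

We count $b,o,A,B$ as the variables of the switch. So it has four
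variables and total degree four.

\begin{lemma}\label{l-switch}
If the factors $(\ref{switch})$ are nonzero, then the following hold.
\begin{itemize}
\item[\rm(a)] $a\le b$.
\item[\rm(b)] If $a=b$ and $y_a\in\{0,1\}$, then $o=y_a$.
\item[\rm(c)] If $y_0,y_1\in\{0,1\}$, then $o\in\{y_0,y_1\}$.
\item[\rm(d)] If $y_0=y_1=1$, then $o=1$ and the switch does not jump.
\end{itemize}
Conversely, let $a=b$, and let $y_0,y_1\in\{0,1\}$ be not both zero.
Then exactly one choice of $o,A,B$ makes the factors $(\ref{switch})$
nonzero. For this choice each of them is $\pm1$, and their product times
$(-1)^{b+o+A+B}$ is $-1$.
\end{lemma}

\begin{proof}
The first factor requires that $a=0$ and $A=1$, or that $b=1$ and $B=1$.
This shows (a). If $A=1$, then the second factor gives $o+y_0\ne1$,
which means $o=y_0$ when $y_0\in\{0,1\}$. The same holds for $B$
and~$y_1$. This shows (b) and (c). In (d) we have $o=1$ by (c), so the
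last two factors are $A$ and $B$. Hence $A=B=1$, and the first factor is
$1-a-b$, which excludes a jump.

For the converse, let $a=b=0$. Then $A=1$ and $o=y_0$ are necessary. The
third factor is then nonzero exactly for $B=y_0+y_1-1$. The three
factors are $1$, $2o-1$, and $2B-1$. Because $(-1)^z(2z-1)=-1$ for
$z\in\{0,1\}$, the signed product is $(-1)^A(-1)(-1)=-1$. The case
$a=b=1$ is the same with $A,y_0$ and $B,y_1$ exchanged, except that both
the first factor and $(-1)^b$ are now~$-1$.
\end{proof}

By (a), every chain is nondecreasing in a solution. A constant chain
stores a bit, which its switches use to select one of their inputs.
Part~(d) is the cancellation in (\ref{pf}). It will be our means of
showing that a chain is constant when its ends are not prescribed.

Next we store one of $\rho$ values, using one chain for each value. A
\emph{flag} is a form whose value is $0$ or $1$ in every solution.

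\begin{definition}\label{d-register}
A \emph{register} $X$ with values $0,\ldots,\rho-1$, where $\rho\ge2$,
has a flag $t$ and chains $X_0,\ldots,X_{\rho-1}$. Let $c_k$ be the
first and $w_k$ the last variable of $X_k$, and let $h_0=w_0$. For each
$j\in[\rho-1]$, the register has two new variables $g_j,h_j$ and the two
factors
\begin{equation}\label{register}
\binom{h_{j-1}+w_j+g_j-t-1}{2},\qquad g_j+h_j+t-1 .
\end{equation}
It has one more linear factor, called its \emph{demand}, which is
specified separately. The register is \emph{awake} if $t=1$ and
\emph{asleep} if $t=0$. It \emph{holds} the value $k$ if it is awake,
$X_k$ consists of ones, and its other chains consist of zeros. It is
\emph{idle} if it is asleep and all its chains consist of ones.
\end{definition}

We count the $c_k$, $g_j$, and $h_j$ with $j\ge1$ as the variables of
the register. There are $3\rho-2$ of them, and this is also the total
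degree of its factors, including the demand. A register with $\rho=2$ is
called \emph{binary}, and we say that its chain $X_1$ \emph{carries} its
bit. The symbols $c_k$ always refer to the register under discussion.

\begin{lemma}\label{l-register}
In a solution, every register has the following properties.
\begin{itemize}
\item[\rm(a)] If it is awake, then at most one $c_k$ is $1$, and if
$c_k=1$, then it holds~$k$.
\item[\rm(b)] If it is asleep and no switch on its chains jumps, then
all variables of its chains are equal.
\end{itemize}
Conversely, suppose that the flag and the chains are those of an idle
register, or of a binary register that holds a value. Then exactly one
choice of the $g_j,h_j$ makes the factors $(\ref{register})$ nonzero.
For this choice they are all~$1$, and the sum of the variables of the
register has the parity of~$\rho$.
\end{lemma}

\begin{proof}
For $t=1$, the factors (\ref{register}) are nonzero if and only if
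$h_{j-1}+w_j\le1-g_j\le h_j$. Hence $w_0+\cdots+w_{\rho-1}\le1$, and (a)
follows because chains are nondecreasing. For $t=0$, they are nonzero if
and only if $h_{j-1}=w_j=g_j=h_j$. Hence all $w_k$ are equal, which
gives~(b).

For an idle register, these conditions give $g_j=h_j=1$, so all
$3\rho-2$ variables are~$1$. For a binary register that holds a value,
they give $g_1=0$ and $h_1=1$, so that $c_0+c_1+g_1+h_1=2$. The binomial
factors are $\binom22=1$ and $\binom{-1}2=1$, respectively, and the
linear factors are~$1$.
\end{proof}

Consider now a Boolean circuit of NAND gates, in which every output is a
gate and every input bit is carried by some chain. We represent each
gate by a binary register, and use the same flag for all gates of the
circuit. If the two arguments of a gate are carried by the chains $Z$
and $Z'$, then its demand is
\begin{equation}\label{gate}
\bigl[Z:\;c_1,\;[Z':c_1,c_0]\,\bigr].
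\end{equation}
The switches in (\ref{gate}) are the \emph{switches of the circuit}. Any
other switch on a chain of one of its gates is called a \emph{reader} of
the circuit.

\begin{lemma}\label{l-circuit}
In a solution, every circuit has the following properties.
\begin{itemize}
\item[\rm(a)] If it is awake and its input chains are constant, then
every gate holds its correct value.
\item[\rm(b)] If it is asleep and no reader jumps, then every gate is
idle, and every switch of the circuit has inputs $(1,1)$ and does not
jump.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), consider the gates in topological order. If $Z$ and $Z'$ are
constant, then by Lemma~\ref{l-switch}(b) the demand (\ref{gate}) equals
$c_k$, where $k$ is the correct value of the gate. So $c_k=1$, and the
gate holds~$k$.

For (b), consider the gates in the reverse order. A switch on a chain of
the current gate is a reader or belongs to a gate that has already been
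considered, so it does not jump. By Lemma~\ref{l-register}(b), all chain
variables of the gate are equal. By Lemma~\ref{l-switch}(c), their
common value equals the demand, so it is~$1$. Hence the gate is idle,
and Lemma~\ref{l-switch}(d) applies to both switches in~(\ref{gate}).
\end{proof}

So the absence of jumps is passed from the inputs to the outputs when a
circuit is awake, and from the outputs to the inputs when it is asleep.

\section{Encoding a bipartite graph}
\label{s-encode}

This section constructs a product system whose solutions are the
vertices of nonzero degree in an exponentially large graph. In order to
treat counting modulo $q$ and directed paths together, we give signs to
the edges.

\begin{definition}\label{d-graph}
A \emph{colored graph} is a bipartite graph with a copy of
$\{0,1\}^\ell$ on each side, where $\ell\ge1$. Each edge has a color in
$\{0,\ldots,r-1\}$, where $r\ge2$, and the edges of each color form a
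matching. Each color $k$ has a sign $\omega_k\in\{1,-1\}$. The graph is
given by four circuits. For a left vertex $u$, the circuit $E$ computes
bits $e_k(u)$ that tell if $u$ has an edge of color~$k$. If it does,
then the circuit $F$ computes the other end $F(u,k)$ of that edge, where
$k$ is given as a unit vector of $r$ bits. The circuits $E'$ and $F'$
compute $e'_k(v)$ and $F'(v,k)$ in the same way for a right vertex~$v$.
The \emph{signed degrees} are
\[
d(u)=\sum_k\omega_ke_k(u),\qquad d'(v)=\sum_k\omega_ke'_k(v).
\]
\end{definition}

The construction follows the proof by double counting that
$\sum_ud(u)=\sum_vd'(v)$. Start with a left vertex $u$, choose the color
of one of its edges, and compute the other end~$v$. Then regard $v$ as
given and $u$ as computed from it, erase $u$, and sum over the colors.
We divide this into $T=4\ell+r$ small steps, which are governed by a
clock.

The \emph{clock} is a chain $\tau_0,\ldots,\tau_T$. Its switch on the
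pair $(\tau_{j-1},\tau_j)$ is called \emph{clock switch}~$j$. If this
switch has inputs $y_1=y$ and $y_0=y'$, then we write its output as
\[
\langle j:\;y\to y'\rangle .
\]
In a solution, the clock consists of $\theta$ zeros followed by ones,
where $0\le\theta\le T+1$. We call $\theta$ the \emph{time}. Clock
switch $j$ selects $y$ if $\theta<j$, jumps if $\theta=j$, and selects
$y'$ if $\theta>j$. We use the four flags
\[
\mu=\tau_0,\qquad\lambda=\tau_\ell,\qquad
\lambda'=1-\tau_{T-\ell},\qquad\mu'=1-\tau_T .
\]
They equal $1$ exactly when $\theta=0$, $\theta\le\ell$,
$\theta\ge T+1-\ell$, and $\theta=T+1$, respectively.

There are binary registers $U^i$ and $V^i$ for $i\in[\ell]$, which store
the bits of $u$ and~$v$. There is a register $C$ with $r$ values, whose
chains $C_k$ carry the unit vector of the color. The four circuits are
represented as in Section~\ref{s-switch} and take their inputs from
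these registers. The flags are as follows.
\[
\begin{array}{l|cccc}
\text{registers}&U^i\text{ and }E&V^i\text{ and }E'&F\text{ and }F'&C\\
\hline
\text{flag }t&1-\lambda'&1-\lambda&1-\lambda-\lambda'&1-\mu-\mu'
\end{array}
\]

It remains to define the demands of $U^i$, $V^i$, and~$C$. For $X=U^i$,
let $s=\lambda$ and let $Z$ carry the $i$th output of~$F'$. For $X=V^i$,
let $s=\lambda'$ and let $Z$ carry the $i$th output of~$F$. In both
cases, put
\begin{equation}\label{mask}
\hat c_k=c_k+1-[X_k:1-s,\,1]\qquad(k=0,1)
\end{equation}
and
\[
\free(X)=c_0+c_1+t-1,\qquad
\cpy(X)=[Z:\hat c_0,\hat c_1],\qquad
\rest(X)=c_1 .
\]
For an awake register and $s=0$, the first two forms say that $X$ holds
an arbitrary value, and that it holds the value carried by $Z$,
respectively. The purpose of (\ref{mask}) is to give the switch
$\cpy(X)$ the inputs $(1,1)$ when $s=1$. The demands are
\begin{align}
U^i:&\quad\bigl\langle T+1-i:\;
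 \langle\ell+i:\;\free(U^i)\to\cpy(U^i)\rangle\to\rest(U^i)\bigr\rangle,
 \label{demU}\\
V^i:&\quad\bigl\langle i:\;\rest(V^i)\to
 \langle T+1-\ell-i:\;\cpy(V^i)\to\free(V^i)\rangle\bigr\rangle .
 \label{demV}
\end{align}
For the register $C$ and each color $k$, let $Z_k$ and $Z'_k$ carry the
outputs $e_k$ and $e'_k$ of $E$ and $E'$, and put
\begin{equation}\label{test}
\begin{aligned}
m_k&=2-c_k+\mu'-[C_k:1,\,1-\lambda'+\mu'],&\qquad
\eta_k&=[Z_k:m_k,1],\\
m'_k&=2-c_k+\mu-[C_k:1,\,1-\lambda+\mu],&
\eta'_k&=[Z'_k:m'_k,1].
\end{aligned}
\end{equation}
The demand of $C$ is
\begin{equation}\label{J}
J=\sum_{k=0}^{r-1}\omega_k\bigl(c_k-1+
\langle2\ell+1+k:\;\eta_k\to\eta'_k\rangle\bigr).
\end{equation}

Each of the clock switches $1,\ldots,T$ occurs exactly once in
(\ref{demU}), (\ref{demV}), and (\ref{J}). The readers of $E$, $E'$,
$F$, $F'$ are the switches $\eta_k$, $\eta'_k$, $\cpy(V^i)$,
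$\cpy(U^i)$, respectively. Every variable except $\tau_0$ has been
counted with exactly one switch or register. So the number of variables
exceeds the total degree by one, and we have a product system. It is
computed from the four circuits in polynomial time.

\begin{theorem}\label{t-encode}
The product system of a colored graph has the following properties.
\begin{itemize}
\item[\rm(a)] Its solutions are in bijection with the vertices of
nonzero signed degree. The bijection and its inverse are computable in
polynomial time.
\item[\rm(b)] In the solution for a vertex, the linear factor $J$ equals
the signed degree of that vertex, and every other factor is $\pm1$.
\item[\rm(c)] There is an $\varepsilon\in\{1,-1\}$ so that the solution
for a left vertex $u$ has weight $\varepsilon\,d(u)$, and the solution
for a right vertex $v$ has weight $-\varepsilon\,d'(v)$.
\end{itemize}
\end{theorem}

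\begin{proof}
Consider a solution with time~$\theta$. We first show that
$1\le\theta\le T$ is impossible. In each case we prove that clock
switch~$\theta$, which jumps, has inputs $(1,1)$, contrary to
Lemma~\ref{l-switch}(d).

We use the following observation. If $\lambda'=0$, then $\mu'=0$, so the
switch in $m_k$ has inputs $(1,1)$ and $m_k=1-c_k$. Hence $c_k=0$
implies $\eta_k=1$. The same holds for $m'_k$ and $\eta'_k$ if
$\lambda=0$.

\smallskip
\emph{Case 1: $\ell<\theta\le T-\ell$.}
All four flags $\mu,\lambda,\lambda',\mu'$ are zero, and all registers
are awake. Let $X$ be $U^i$ or $V^i$. Then $\hat c_k=c_k$ in
(\ref{mask}). The demand of $X$ equals the output of its inner clock
switch, whose inputs $\free(X)=c_0+c_1$ and $\cpy(X)$ are in $\{0,1\}$.
If $c_0=c_1=0$, then both inputs are zero, and so is the demand. Hence
$X$ holds a value, and $\free(X)=1$. Let $u$ and $v$ be the vertices
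that these registers hold.

In the register $C$, if $c_j=0$, then $\eta_j=\eta'_j=1$ and the $j$th
term of (\ref{J}) is zero. Because $J\ne0$, the register $C$ holds a
color $k$, and clock switch $2\ell+1+k$ has output~$1$. By
Lemma~\ref{l-circuit}(a), all four circuits compute correctly. Therefore
$\eta_k=e_k(u)$ and $\eta'_k=e'_k(v)$, and
\[
\cpy(U^i)=1\iff u_i=F'(v,k)_i,\qquad
\cpy(V^i)=1\iff v_i=F(u,k)_i .
\]
The demands (\ref{demU}), (\ref{demV}), and (\ref{J}) now give the
following.
\begin{itemize}
\item If $\theta\le2\ell$, then $v=F(u,k)$ and $e_k(u)=1$.
\item If $2\ell<\theta\le2\ell+r$, then $v=F(u,k)$ and $u=F'(v,k)$, and
by Lemma~\ref{l-switch}(c) at least one of $e_k(u)$ and $e'_k(v)$
is~$1$.
\item If $\theta>2\ell+r$, then $u=F'(v,k)$ and $e'_k(v)=1$.
\end{itemize}
In each case, $uv$ is an edge of color~$k$. Consequently,
$\cpy(U^i)=\cpy(V^i)=1$ for all~$i$, and $\eta_j=\eta'_j=1$ for all~$j$.
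So clock switch $\theta$ has inputs $(1,1)$.

\smallskip
The next two cases share a first step. Let $\theta\le\ell$, so that
$\lambda=1$ and $\lambda'=\mu'=0$. The register $U^i$ is awake and its
demand equals $\free(U^i)=c_0+c_1$, so it holds a value~$u_i$. Its
switches in (\ref{mask}) have inputs $(0,1)$ and outputs $c_k$, which
gives $\hat c_0=\hat c_1=1$. Hence no reader of $F'$ jumps, and
Lemma~\ref{l-circuit}(b) applies to~$F'$. The register $V^i$ is asleep.
Its switches in (\ref{mask}) have inputs $(1,1)$, so they do not jump,
and $\hat c_k=c_k$. The clock switches in (\ref{J}) select $\eta_k$, so
by the observation above, $J\ne0$ implies that $c_k=1$ for some color
$k$ in the register~$C$.

\smallskip
\emph{Case 2: $1\le\theta\le\ell$.}
Here $\mu=0$, so $C$ is awake and holds a color. The switch in $m'_k$
has inputs $(1,0)$ and output $1-c_k$, which gives $m'_k=1$ for all~$k$.
Hence no reader of $E'$ jumps, and Lemma~\ref{l-circuit}(b) applies
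to~$E'$. The switches on the chains of $V^\theta$ belong to $E'$, to
$F'$, or to (\ref{mask}), so none of them jumps. By
Lemma~\ref{l-register}(b), this register has $c_0=c_1$. Therefore
$\cpy(V^\theta)=\rest(V^\theta)=c_1$. The inner clock switch in
(\ref{demV}) selects $\cpy(V^\theta)$, so both inputs of clock switch
$\theta$ equal~$c_1$. Its output is then $c_1$ as well, and is the
demand of $V^\theta$. So both inputs are~$1$.

\smallskip
\emph{Case 3: $\theta=0$.}
The demand of $V^i$ equals $c_1$, so the chain $V^i_1$ consists of ones.
The only switch on $V^i_0$ is the one in (\ref{mask}), which does not
jump. By Lemma~\ref{l-register}(b), $V^i$ is idle. So $\cpy(V^i)$ has
inputs $(1,1)$, and Lemma~\ref{l-circuit}(b) applies to~$F$. Because
$\lambda=\mu=1$, the switches in $m_k$ and $m'_k$ all have inputs
$(1,1)$. The other switches on the chains of $C$ belong to $F$ or~$F'$.
Hence none of them jumps. The register $C$ is asleep and has some
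$c_k=1$, so it is idle. This gives $m_k=0$ and $m'_k=1$ for all~$k$, and
Lemma~\ref{l-circuit}(b) applies to~$E'$. The circuit $E$ is awake and
computes correctly. Thus $\eta_k=e_k(u)$, $\eta'_k=1$, and $J=d(u)$.

We have shown that in a solution with $\theta=0$, all chains are
constant and are determined by a left vertex $u$ with $d(u)\ne0$: the
clock consists of ones, the $U^i$ and the gates of $E$ hold their values
for~$u$, and all other registers are idle.

Conversely, assign the chains in this way for any left vertex $u$, and
evaluate the nested switches from the inside out. All their inputs are
in $\{0,1\}$, and no switch has inputs $(0,0)$, as follows. For a gate
of $E$, the inner switch in (\ref{gate}) has distinct inputs, and the
outer switch selects an input equal to~$1$. The switches $\eta_k$, and
those in (\ref{mask}) for $U^i$, have inputs $(0,1)$. The outer switch
in (\ref{demU}) selects an input equal to~$1$. The clock switches in
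(\ref{J}) have the input $\eta'_k=1$. All other switches have inputs
$(1,1)$, where we use that $\free(U^i)=\free(V^i)=1$. By the converse
parts of Lemmas \ref{l-switch} and~\ref{l-register}, there is a unique
way to assign the remaining variables so that the factors (\ref{switch})
and (\ref{register}) are nonzero, and these factors are then $\pm1$. All
demands are $1$, except for $J=d(u)$. So the solutions with $\theta=0$
correspond exactly to the left vertices with $d(u)\ne0$, and they
fulfill~(b).

\smallskip
The remaining cases $\theta>T-\ell$ follow by symmetry. Exchange $U^i$
with $V^i$ and primed with unprimed symbols, and replace $\theta$ by
$T+1-\theta$. This preserves the flags, as well as the inputs that the
clock switches select at these times, and parts (c) and (d) of
Lemma~\ref{l-switch} are symmetric in the two inputs. So there is no
solution with $T-\ell<\theta\le T$, and the solutions with $\theta=T+1$
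correspond exactly to the right vertices with $d'(v)\ne0$, where
$J=d'(v)$. This proves (a) and~(b).

For (c), group the terms of (\ref{weight}) by switches and registers. By
Lemmas \ref{l-switch} and~\ref{l-register}, every switch contributes
$-1$, and every register with $\rho$ values contributes $(-1)^\rho$
times its demand. So up to a fixed sign the weight is $(-1)^{\tau_0}J$,
where $\tau_0=1$ for left vertices and $\tau_0=0$ for right vertices.
\end{proof}

\section{Zero sums and hyperplanes}
\label{s-zero}

We now replace the factors of a product system by linear constraints. In
Olson's bound, each congruence modulo $q$ accounts for $q-1$ variables.
The next lemma shows that a factor of degree $d$ can be enforced at a
net cost of exactly $d$ variables. It also ensures that the new
variables do not create a second copy of the known solution.

\begin{lemma}\label{l-congr}
Let $q\ge3$, let $f$ be a factor of degree $d$, and let $x^*$ be a point
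of the cube with $f(x^*)=\pm1$. For some $\nu\in\{1,2\}$, one can write
down $\nu$ affine congruences modulo $q$ in $x$ and in $\nu(q-1)-d$ new
variables $z$ with the following properties.
\begin{itemize}
\item[\rm(a)] Every $0$-$1$ solution $(x,z)$ fulfills $f(x)\ne0$. If $f$
is linear, then $f(x)\not\equiv0\pmod q$.
\item[\rm(b)] There is exactly one $0$-$1$ solution with $x=x^*$, and it
is easy to compute.
\end{itemize}
\end{lemma}

\begin{proof}
If $f$ is a form $L$, we may assume $L(x^*)=1$ by changing its sign. Use
the congruence
\[
L\equiv1+z_1+\cdots+z_{q-2}.
\]
Its right-hand side lies between $1$ and $q-1$, and is $1$ only for
$z=0$.

If $f=\binom L2$, then $L(x^*)\in\{2,-1\}$. Replacing $L$ by $1-L$ does
not change $f$, so we may assume $L(x^*)=2$. Use the congruence
\[
L\equiv2+z_1+\cdots+z_{q-3}.
\]
Its right-hand side lies between $2$ and $q-1$, so that
$L\notin\{0,1\}$, and is $2$ only for $z=0$.

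Finally, let $f=\alpha A-\beta B$, and put $P=\alpha+A$ and
$Q=\beta+B$. Then $f\ne0$ if and only if exactly one of $P$ and $Q$
equals~$2$. By symmetry we may assume $P(x^*)=2$ and $Q(x^*)\le1$. With
a new variable $z_0$, consider the two factors
\begin{equation}\label{split}
\binom{P-Q+z_0}{2},\qquad Q+z_0-1 .
\end{equation}
Suppose that both are nonzero. If $Q\le1$, then the second gives
$z_0=Q$, and then the first gives $P=2$. If $Q=2$, then the first gives
$P\ne2$. So $f\ne0$ in both cases. For $x=x^*$, the value $z_0=Q(x^*)$
is forced and makes both factors $\pm1$. We can therefore apply the
first two constructions to (\ref{split}). This gives two congruences and
$1+(q-3)+(q-2)=2(q-1)-2$ new variables.
\end{proof}

\begin{theorem}\label{t-zero}
For every prime $p$ and every power $q\ge3$ of $p$, the problem $\zs_q$
is $\PPA_p$-complete.
\end{theorem}

\begin{proof}
Membership holds by Proposition~\ref{p-member}. For hardness, consider
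an instance of $\bip_q$ with the given left vertex $u^*$ of degree~1.
Give an edge $uv$ the color $(i,j)$ if $v$ is the $i$th neighbor of $u$
and $u$ is the $j$th neighbor of~$v$, in lexicographic order. There are
$q^2$ colors, and each of them forms a matching. Give all colors the
sign~$1$. This is a colored graph whose circuits are obtained in
polynomial time, and its signed degrees are the ordinary degrees.

Take its product system, with $N$ variables, and let $x^*$ be the
solution for~$u^*$. By Theorem~\ref{t-encode}(b), all factors are $\pm1$
at $x^*$, including~$J$. Apply Lemma~\ref{l-congr} to each of them. If
this gives $m$ congruences in total, then the number of variables is
\[
N+(q-1)m-(N-1)=(q-1)m+1 .
\]
There is exactly one solution $(x^*,z^*)$ with $x=x^*$. Substitute $1-y$
for every variable that is $1$ in this solution, where $y$ is a new
variable each time. Then the known solution becomes the zero vector. So
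the congruences become homogeneous and form an instance of $\zs_q$.

A nonzero solution of this instance gives a solution $(x,z)$ of the
original congruences with $x\ne x^*$. By Lemma~\ref{l-congr}(a), $x$ is
a solution of the product system, and $J(x)\not\equiv0\pmod q$. By
Theorem~\ref{t-encode}, it yields a vertex other than $u^*$ whose degree
is not divisible by~$q$.
\end{proof}

\begin{corollary}\label{c-chev}
For every odd prime $p$, the problem $\chev_p$ is $\PPA_p$-complete.
This holds already for finding a nontrivial common zero of $m$ diagonal
forms $\sum_ja_{ij}x_j^{p-1}$ in $(p-1)m+1$ variables over $\F_p$.
\end{corollary}

\begin{proof}
Let $(a_{ij})$ be the matrix constructed in Theorem~\ref{t-zero} for
$q=p$. A nontrivial common zero $x$ gives the nonzero $0$-$1$ solution
$y_j=x_j^{p-1}$.
\end{proof}

For $p=3$, these are $m$ diagonal quadratic forms in $2m+1$ variables.
The case $q=4$ of Theorem~\ref{t-zero} is a PPA-complete problem about
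$3m+1$ vectors in $\Z_4^m$.

Hardness does not depend on exceeding Olson's bound by only one. A block
diagonal matrix with $k$ copies of an instance exceeds the bound by~$k$,
and each of its solutions solves one of the copies. Take
$k=m^{\lceil1/\epsilon\rceil}$ for a fixed $\epsilon>0$. This shows that
$\zs_q$ remains $\PPA_p$-complete for $m\times n$ matrices with
$n\ge(q-1)m+m^{1-\epsilon}$.

We turn to the integers. Alon and F\"uredi (1993) proved that fewer than
$N$ hyperplanes cannot cover all vertices of $\{0,1\}^N$ except one. If
the hyperplanes are given by forms $L_1,\ldots,L_{N-1}$, then the
uncovered vertices are the solutions of a product system with only
linear factors, and have a sign as in Definition~\ref{d-system}.

Recall that the class PPAD is defined by the following problem
(Papadimitriou, 1994). A digraph on $\{0,1\}^\ell$ with all in- and
outdegrees at most one is given by circuits for successors and
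predecessors, together with a source. The task is to find a sink or
another source. If a sink is required, then one obtains the class PPADS
(Beame et al., 1998).

\begin{theorem}\label{t-cube}
Given $N-1$ hyperplanes with integer coefficients and a vertex of
$\{0,1\}^N$ that lies on none of them, finding another such vertex is
PPAD-hard. Finding one of opposite sign is PPADS-hard.
\end{theorem}

\begin{proof}
Turn the digraph into a colored graph with $\omega_0=1$ and
$\omega_1=-1$. The left vertices are its nodes. For each arc $(u,u')$,
join the right vertex with the name $u$ to the left vertex $u$ with
color~$0$, and to the left vertex $u'$ with color~$1$. Then sources have
signed degree~$1$, sinks have signed degree $-1$, and all other left and
right vertices have signed degree~$0$. By Theorem~\ref{t-encode}, the
solutions of the product system correspond to the sources and the sinks,
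with one sign for sources and the opposite sign for sinks.

On the cube we have $2\binom L2=L(L-1)$ and
\[
2(\alpha A-\beta B)=(\alpha+A-\beta-B)(\alpha+A+\beta+B-1).
\]
So every factor of degree two can be replaced by two linear factors.
This gives $N-1$ hyperplanes, and changes neither the solutions nor
their signs.
\end{proof}

\section{Related work}
\label{s-related}

Belovs, Ivanyos, Qiao, Santha, and Yang (2017) gave PPA-complete
problems based on the Chevalley--Warning theorem and the Combinatorial
Nullstellensatz over $\F_2$. Their polynomials are described by
arithmetic circuits of a special shape, which certifies that the
monomials of top degree cancel. Bj\"orklund (2026) proved NP-hardness
for the Combinatorial Nullstellensatz with polynomials given by general
arithmetic circuits. In our problems the input is a matrix or a graph,
and existence of a solution follows from its dimensions alone.

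The closest earlier work is that of G\"o\"os et al.\ (2020). Their
$\PPA_p$-complete problem has explicit polynomials. However, it replaces
the bound on the degrees by a weaker condition on monomials, and its
input includes a permutation of order $p$ that groups unwanted points
into orbits. Corollary~\ref{c-chev} shows that for odd $p$ neither
extension is needed. They also study the zero-sum problem under the name
$\mathrm{BIS}_q$, and reduce it to $\chev_p$ when $q=p$.

For much longer sequences, zero sums can be found in polynomial time.
G\"o\"os et al.\ (2020) show this for powers of two by repeated Gaussian
elimination. Imran and Ivanyos (2023) need $m^{O(p\log p)}$ vectors in
$\Z_p^m$ for fixed~$p$, and Kothari, O'Donnell, and Wu (2025) give
further algorithms of this kind. At Olson's bound, we know of no earlier
published hardness result.

The oriented pivoting systems of V\'egh and von Stengel (2015) generalize
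the index of Shapley (1974), and apply to the Euler complexes of Edmonds
(2009). Their Theorem~3 uses the two opposite signs of an almost
completely labeled state to give a direction to a path that is already
there, which places a problem in PPAD. We use the same cancellation for
hardness, to remove the inner states of a path from the set of
solutions. Lemma~\ref{l-switch}(d) is the vanishing of the Pfaffian of
an Euler digraph in the case of a four-cycle, and
Theorem~\ref{t-encode}(c) corresponds to the opposite signs at the two
ends of a pivoting path.

Two other ingredients are familiar. Computing $v$ from $u$ and then
erasing $u$ with the inverse circuit is the method of Bennett (1973) for
reversible computation. A unary clock whose time is the position of a
single jump is used in quantum complexity theory (Kitaev, Shen, and
Vyalyi, 2002).

\section{Regular subgraphs}
\label{s-graphs}

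In this section, graphs may have parallel edges but no loops. A
\emph{$q$-divisible subgraph} is a nonempty set of edges in which every
vertex has a degree divisible by~$q$. Let $\delta=0$ if $q$ is odd and
$\delta=q/2$ if $q$ is even. Alon, Friedland, and Kalai (1984) proved
that a graph with $n$ vertices and more than $(q-1)n-\delta$ edges has a
$q$-divisible subgraph. If the maximum degree is at most $2q-1$, then
this is a $q$-regular subgraph.

For $q=2$, the problem is to find a cycle. Varga (2014) posed its
complexity as open for all other $q$, and proved membership in PPA for
powers of two. The following theorem settles all these cases.

\begin{theorem}\label{t-graph}
Let $q\ge3$ be a power of the prime $p$. Finding a $q$-divisible
subgraph in a graph with $n$ vertices and more than $(q-1)n-\delta$
edges is $\PPA_p$-complete. This remains true for graphs of maximum
degree at most $2q-1$.
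\end{theorem}

\begin{proof}
For membership, take a variable for each edge and a congruence modulo
$q$ for each vertex. For odd $q$, Proposition~\ref{p-member} applies
directly. For even $q$, replace the congruence of one vertex by the
condition that the number of chosen edges is divisible by $q/2$. Then
the sum of all degrees is divisible by $q$, so the omitted congruence
follows from the others. Now $\sum_i(q_i-1)=(q-1)n-\delta$, and the
proposition applies again.

For hardness, we reduce from $\zs_q$ in three steps. The \emph{surplus}
of a matrix is its number of columns minus $q-1$ times its number of
rows. The surplus of a graph is its number of edges minus $q-1$ times
its number of vertices. By deleting columns, we may start with a matrix
of surplus~$1$. We construct a graph of surplus $1-\delta$.

First, append a row that is minus the sum of all rows. Then append
$q-1-\delta$ columns that have entry $2$ in the new row and are zero
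elsewhere. Suppose that a solution uses $k$ of the new columns. Adding
all congruences gives $2k\equiv0\pmod q$. Because $2$ has order
$q-\delta$ in the additive group $\Z_q$, this implies $k=0$. So the
solutions are unchanged, and the surplus is now $1-\delta$. Represent
the entries $a_{ij}$ by integers from $0$ to $q-1$. Every column sum is
congruent to $0$ or $2$ modulo~$q$.

Second, create a vertex for each row. For column $j$, choose $k\ge1$ so
that $(q-2)k+2$ is at least the column sum and is congruent to it
modulo~$q$. This is possible with $k$ of polynomial size because
$q\ge3$: take $k\equiv1$ if the sum is congruent to $0$, and $k\equiv0$
if it is congruent to~$2$. Increase one entry of the column by a
multiple of $q$ so that the sum becomes exactly $(q-2)k+2$. Add a path
with $k$ new vertices. To give all of them degree~$q$, we need
$qk-2(k-1)=(q-2)k+2$ further edges. Let $a_{ij}$ of these edges lead to
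the vertex of row~$i$, for each~$i$.

A $q$-divisible subgraph contains all or none of the edges at a vertex
of degree~$q$. Because the path is connected, it contains all or none of
the edges for column~$j$. So the $q$-divisible subgraphs correspond to
the nonempty sets of columns with sum zero. Column $j$ has been replaced
by $k$ vertices and $(q-1)k+1$ edges, which leaves the surplus
unchanged.

Third, consider in turn each vertex of degree $D\ge2q$. Replace it by
vertices $1,\ldots,2D-1$, where consecutive vertices are joined by a
bundle of $q-1$ parallel edges. Attach its $D$ old edges to the $D$
odd-numbered vertices, one to each. This adds $2D-2$ vertices and
$(q-1)(2D-2)$ edges, so the surplus is unchanged. The new vertices have
degree at most $2q-1$.

Consider a $q$-divisible subgraph after such a replacement. The sum of
its degrees at the odd-numbered vertices, minus the sum at the
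even-numbered vertices, is the number of the $D$ old edges that it uses.
This number is therefore divisible by~$q$. If it is zero, then the first
bundle is not used, because it has fewer than $q$ edges, and by
induction no bundle is used. So deleting the bundles and merging the new
vertices leaves a nonempty $q$-divisible subgraph of the previous graph.
Hence every $q$-divisible subgraph of the final graph yields a solution
of the instance of $\zs_q$.
\end{proof}

\section{Conclusions}
\label{s-concl}

For prime powers $q\ge3$, Olson's theorem and the theorem of Alon,
Friedland, and Kalai are as hard to make constructive as the general
counting argument modulo~$p$. Several questions remain.

The zero-sum problem is hard for $(q-1)m+m^{1-\epsilon}$ vectors. Is it
still hard for $cm$ vectors with some constant $c>q-1$? Our construction
has no variables to spare, and taking disjoint copies does not reach
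this range.

For $q=3$, the graphs of Theorem~\ref{t-graph} have many vertices of
degree three and five. The theorem does not cover the best-known special
case, a 4-regular graph with one additional edge, and we do not know the
complexity of finding a cubic subgraph there.

The forms in Corollary~\ref{c-chev} have degree $p-1$. For $p\ge5$, we
do not know if quadratic equations suffice. Finally,
Theorem~\ref{t-cube} proves only hardness. The weights of the uncovered
vertices can be exponentially large, so membership in PPAD does not
follow directly from their signs.

\section*{References}
\begingroup
\small
\setlength{\parindent}{-2em}
\setlength{\leftskip}{2em}
\setlength{\parskip}{.4ex}
\noindent\hspace*{-2em}%
Alon, N. (1999), Combinatorial Nullstellensatz. Combinatorics,
Probability and Computing 8, 7--29.

Alon, N., S. Friedland, and G. Kalai (1984), Regular subgraphs of almost
regular graphs. Journal of Combinatorial Theory, Series B 37, 79--91.

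Alon, N., and Z. F\"uredi (1993), Covering the cube by affine
hyperplanes. European Journal of Combinatorics 14, 79--83.

Beame, P., S. Cook, J. Edmonds, R. Impagliazzo, and T. Pitassi (1998),
The relative complexity of NP search problems. Journal of Computer and
System Sciences 57, 3--19.

Belovs, A., G. Ivanyos, Y. Qiao, M. Santha, and S. Yang (2017), On the
polynomial parity argument complexity of the Combinatorial
Nullstellensatz. Proc.\ 32nd Computational Complexity Conference,
article~30.

Bennett, C. H. (1973), Logical reversibility of computation. IBM Journal
of Research and Development 17, 525--532.

Bj\"orklund, A. (2026), The arithmetic circuit Combinatorial
Nullstellensatz is NP-hard. arXiv:2606.08646.

Chevalley, C. (1935), D\'emonstration d'une hypoth\`ese de M.~Artin.
Abhandlungen aus dem Mathematischen Seminar der Universit\"at Hamburg
11, 73--75.

Edmonds, J. (2009), Euler complexes. In: Research Trends in
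Combinatorial Optimization, Springer, Berlin, 65--68.

G\"o\"os, M., P. Kamath, K. Sotiraki, and M. Zampetakis (2020), On the
complexity of modulo-$q$ arguments and the Chevalley--Warning theorem.
Proc.\ 35th Computational Complexity Conference. arXiv:1912.04467.

Hollender, A. (2021), The classes PPA-$k$: Existence from arguments
modulo~$k$. Theoretical Computer Science 885, 15--29. arXiv:1912.03729.

Imran, M., and G. Ivanyos (2023), Zero sum subsequences and hidden
subgroups. arXiv:2304.08376.

Kitaev, A. Yu., A. H. Shen, and M. N. Vyalyi (2002), Classical and
Quantum Computation. American Mathematical Society, Providence.

Kothari, R., R. O'Donnell, and K. Wu (2025), No exponential quantum
speedup for $\mathrm{SIS}^\infty$ anymore. arXiv:2510.07515.

Olson, J. E. (1969), A combinatorial problem on finite abelian groups,
I. Journal of Number Theory 1, 8--10.

Papadimitriou, C. H. (1994), On the complexity of the parity argument
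and other inefficient proofs of existence. Journal of Computer and
System Sciences 48, 498--532.

Shapley, L. S. (1974), A note on the Lemke--Howson algorithm.
Mathematical Programming Study 1, 175--189.

Varga, L. (2014), Combinatorial Nullstellensatz modulo prime powers and
the parity argument. Electronic Journal of Combinatorics 21(4), P4.44.

V\'egh, L. A., and B. von Stengel (2015), Oriented Euler complexes and
signed perfect matchings. Mathematical Programming 150, 153--178.
arXiv:1210.4694.

Warning, E. (1935), Bemerkung zur vorstehenden Arbeit von Herrn
Chevalley. Abhandlungen aus dem Mathematischen Seminar der Universit\"at
Hamburg 11, 76--83.
\par
\endgroup

\end{document}
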